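\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[A $C^{5/4}$ break-down criterion]{A $C^{5/4}$ break-down criterion for gravity water waves}
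\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider irrotational gravity water waves of infinite depth, in any dimension and with data of any size. We prove that a solution with free surface $y=\eta(t,x)$, $x\in\R^d$, continues past the time $T$ if
\[
\sup_{t<T}\|\na\eta(t)\|_{C^\e}+\int_0^T\|\na\eta(t)\|_{C^{1/4}}^2\,dt<\infty
\]
for some $\e>0$. No bound on the velocity, on the Taylor coefficient or on a Sobolev norm is assumed. In particular, at a break-down time the $C^{5/4}$ norm of the surface is unbounded, and so is either the slope or the $L^{4d/3}$ norm of the mean curvature.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the problem}
Let $d\ge1$ and $g>0$. An incompressible perfect fluid fills the region
\[
\Omega_t=\{(x,y)\in\R^d\times\R:\ y<\eta(t,x)\}
\]
below the free surface $\Sigma_t=\pa\Omega_t$. We write $\na$ for the horizontal gradient and $\na_{x,y}$ for the full one. The velocity is $v=\na_{x,y}\phi$, the pressure is $P$, and there is no surface tension:
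\begin{equation}\label{ww}
\begin{aligned}
&\Delta_{x,y}\phi=0,\qquad \pa_t\phi+\tfrac12|v|^2+gy=-P&&\text{in }\Omega_t,\\
&\pa_t\eta=\pa_y\phi-\na\eta\cdot\na\phi,\qquad P=0&&\text{on }\Sigma_t.
\end{aligned}
\end{equation}
Introduce the slope and the traces
\[
\zeta=\na\eta,\qquad \psi=\phi|_{y=\eta},\qquad U=(V,B)=(\na\phi,\pa_y\phi)|_{y=\eta},\qquad a=-\pa_yP|_{y=\eta}.
\]
The function $a$ is the Taylor coefficient, and $\kappa=\dv(\zeta/\sqrt{1+|\zeta|^2})$ is the mean curvature. The pair $(\eta,\psi)$ determines the flow. We have $\na\psi=V+B\zeta$, and the Zakharov--Craig--Sulem form of \eqref{ww} reads
\begin{equation}\label{zcs}
\pa_t\eta=B-V\cdot\zeta,\qquad \pa_t\psi=-g\eta-\tfrac12|V|^2+\tfrac12B^2-BV\cdot\zeta .
\end{equation}
With $D_t=\pa_t+V\cdot\na$, the trace of the Euler equation is
\begin{equation}\label{VB}
D_tV=-a\zeta,\qquad D_tB=a-g .
\end{equation}

\subsection{Main result}
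The Cauchy problem for large data was solved by Wu \cite{Wu1,Wu2}, who also showed that $a>0$ in infinite depth. Lannes \cite{Lan} treated finite depth. We work with the solutions of Alazard, Burq and Zuily. Set
\[
E_s(t)=\|(\eta,\psi)(t)\|_{H^{s+1/2}}+\|U(t)\|_{H^s}.
\]

\begin{theorem}[\cite{ABZ}]\label{thm:local}
Let $s>1+\frac d2$ and $E_s(0)<\infty$. Then \eqref{zcs} has a unique local solution with $(\eta,\psi)$ continuous in $H^{s+1/2}$ and $U$ continuous in $H^s$. Its lifespan is bounded below in terms of an upper bound for $E_s(0)$ and a positive lower bound for $a(0,\cdot)$.
\end{theorem}

Craig and Wayne \cite{CW} asked for which $\alpha$ a bound on $\|(\eta,\psi)\|_{C^\alpha}$ keeps a solution smooth, and whether break-down can be described by a geometric quantity such as the curvature. Wang and Zhang \cite{WZ} proved that the solution continues past $T$ if
\begin{equation}\label{WZ}
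\sup_{t<T}\|\kappa\|_{L^2\cap L^p}+\int_0^T\|\na U\|_{L^\infty}^6dt<\infty\quad\text{for some }p>2d,
\end{equation}
and the Taylor sign condition holds uniformly. Their work was extended to rotational flows in \cite{WZZZ}, and de Poyferr\'e \cite{dP} gave criteria in H\"older norms over general bottoms. For a droplet with vorticity and a uniform Taylor sign, Ifrim, Pineau, Tataru and Taylor \cite{IPTT} require a surface in $L^\infty_tC^{1+\e}\cap L^1_tC^{3/2}$ and a velocity in $L^\infty_tC^{1/2+\e}\cap L^1_tW^{1,\infty}$. All these criteria, and that of \cite{HIT} for $d=1$, are at or above the level of a $C^{3/2}$ surface and a Lipschitz velocity.

Two works below that level are the closest to ours. For $d=1$, Ai, Ifrim and Tataru \cite{AIT} introduced balanced cubic energy estimates in holomorphic coordinates. Their solutions continue while a scale invariant norm stays small and the $\dot B^{1/4}_{\infty,2}\times\dot B^{3/4}_{\infty,2}$ norm of the slope and the velocity is square integrable in time. They remark that the smallness is not essential. For $d\ge2$, Ifrim, Pineau and Tataru \cite{IPT} recently proved local and global well-posedness near or at the scaling regularity, for data that are small in a critical $L^2$-based Besov space.

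Our main result reaches the exponent of \cite{AIT} in every dimension, for large solutions, using only H\"older norms of the surface.

\begin{theorem}\label{thm:main}
Let $d\ge1$, $s>1+\frac d2$, $\e\in(0,1)$ and $T<\infty$. Let $(\eta,\psi)$ be a solution on $[0,T)$ in the class of Theorem \ref{thm:local}. Assume that
\[
M=\sup_{t<T}\|\na\eta\|_{C^\e}<\infty,\qquad
M'=\min\Big\{\int_0^T\|\na\eta\|_{C^{1/4}}^2dt,\ \int_0^T\|U\|_{C^{3/4}}^2dt\Big\}<\infty .
\]
Then there is $C=C(d,s,g,\e,M,E_s(0))$ such that
\[
a\ge C^{-1},\qquad \sup_{t<T}E_s(t)\le\exp\big(Ce^{C(T+M')}\big),
\]
and the solution continues past $T$.
\end{theorem}

\begin{corollary}\label{cor}
The solution continues past $T$ under any one of the following conditions:
\begin{enumerate}
\item[(a)] $\sup_{t<T}\|\na\eta\|_{C^{1/4}}<\infty$;
\item[(b)] $\sup_{t<T}(\|\na\eta\|_{L^\infty}+\|\kappa\|_{L^p})<\infty$ for some $p\ge4d/3$;
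\item[(c)] $\sup_{t<T}\|\kappa\|_{L^p}+\int_0^T\|\na U\|_{L^\infty}dt<\infty$ for some $p>d$.
\end{enumerate}
\end{corollary}

\begin{remark}
Part (c) contains \eqref{WZ}. It allows every subcritical $p$, lowers the power $6$ to $1$, and drops the $L^2$ bound and the Taylor condition. Part (a), applied for every $s$, shows that $\alpha=5/4$ is admissible in the question of Craig and Wayne for $H^\infty$ data, with no hypothesis on $\psi$.
\end{remark}

\begin{remark}
The homogeneous versions of both integrals in $M'$ are scale invariant. We do not know whether $M<\infty$ alone suffices, which would give $p>d$ in (b), and we do not prove that $5/4$ is optimal. Heuristically it is the limit of the method for $d\ge2$. Waves of frequency $\la$ and slope $\la^{-\alpha}$ exchange energy through four-wave resonances at the rate $\la^{1/2-2\alpha}$, which is unbounded for $\alpha<1/4$.
\end{remark}

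Sections \ref{s:LP}--\ref{s:vel} recover H\"older bounds for $U$ and $a$ from those for the surface. In Sections \ref{s:exp} and \ref{s:sym} we expand the equations to second order, at each point and each scale, around a tilted plane. This replaces smallness. The velocity is not controlled in $W^{1,\infty}$, so we localize frequencies with an approximate deformation gradient, built as a product over scales. In Section \ref{s:en} the remaining cubic terms of the energy identity are removed by a normal form.

Several ideas are borrowed. The good unknown is that of Alinhac, as used in \cite{AM,ABZ}. Normal forms go back to Shatah \cite{Sh}, and their use as balanced corrections of the energy to \cite{HIT,AIT}. Our moving frequency cut-off is related in spirit to the paratransported symbols of \cite{IPT}. The final logarithmic argument is that of \cite{BKM}.

\section{Littlewood--Paley tools}\label{s:LP}

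Until the proof of Theorem \ref{thm:main} is complete we fix a solution as in that theorem, and we may assume $\e<1/8$. Implicit constants depend on $d,s,g,\e,M,E_s(0)$ and on fixed auxiliary functions, but not on time or on frequencies. We write $O(r)$ for a function whose $L^\infty$ norm is $\les r$. The energy $g\|\eta\|_{L^2}^2+\|v\|_{L^2(\Omega_t)}^2$ is conserved, so
\begin{equation}\label{energy}
\|\eta\|_{L^2}+\|v\|_{L^2(\Omega_t)}+\|\eta\|_{C^{1+\e}}\les1 .
\end{equation}

\subsection{Notation}
The letters $\la,\mu,\nu$ denote numbers in $\{1,2,4,\dots\}$. As superscripts they are never powers. Let $\chi\in C_c^\infty(\{|\xi|<2\})$ be real, radial and equal to $1$ for $|\xi|\le1$, and let $\varphi=\chi-\chi(2\,\cdot)$. Set
\[
f^\la=\chi(D/\la)f,\qquad f_1=\chi(D)f,\qquad f_\la=\varphi(D/\la)f\quad(\la\ge2),\qquad D_t^\la=\pa_t+V^\la\cdot\na .
\]
We denote by $\chi_0(\xi)$ a real even cut-off, supported in an annulus and equal to $1$ on the annuli under consideration.

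A \emph{symbol} is a smooth function $p(c,\xi)$ supported in an annulus in $\xi$, where $c$ is a finite-dimensional parameter. Given coefficients $c^\la(t,x)$ with values in a compact set, we put
\[
[p]f(x)=\big(p(c^\la(x),D/\la)f\big)(x)=\int K_p(c^\la(x),z)f(x+z/\la)\,dz .
\]
The kernel $K_p$ is Schwartz in $z$. Before Section \ref{s:exp} we take $c^\la=\zeta^\la$.

\subsection{Commutator estimates}
A \emph{modulus} for $f$ is a sequence $(\om_\nu)$ such that $\|f_\nu\|_{L^\infty}\les\om_\nu$, $\nu^\e\om_\nu$ is nonincreasing and $\nu^{5/6}\om_\nu$ is nondecreasing. It satisfies
\begin{equation}\label{osc}
\|\na f^\la\|_{L^\infty}\les\la\om_\la,\qquad |f(x+z/\la)-f^\la(x)|\les\br z\om_\la .
\end{equation}

\begin{lemma}\label{lem:com}
Let $\om,\om'$ be moduli for $f,h$, and let $p\in C_c^\infty(\R^d)$. Then
\begin{align}
p(D/\la)(fh)&=f^\la p(D/\la)h+h^\la p(D/\la)f+O(\om_\la\om'_\la)\quad\text{if }p(0)=0,\label{com1}\\
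p(D/\la)(f\na h)&=f^\la p(D/\la)\na h+O\Big(\sum_{\nu\ge\la}\nu\om_\nu\om'_\nu\Big).\label{com2}
\end{align}
In both formulas the factor $f^\la$ may be replaced by $f$.
\end{lemma}

\begin{proof}
Fix $x$ and subtract constants so that $f^\la(x)=h^\la(x)=0$. Then \eqref{com1} follows from \eqref{osc}. For \eqref{com2}, write
\[
f\na h=f^\la\na h^\la+\sum_{\nu>\la}\big(f_\nu\na h^\nu-h_\nu\na f^{\nu/2}+\na(f^{\nu/2}h_\nu)\big).
\]
Move the last gradient onto the kernel and use \eqref{osc}. The final assertion follows from $f-f^\la=O(\om_\la)$.
\end{proof}

The next lemma is Landau's interpolation inequality along trajectories. Fix $T'<T$ and let $\cM$ be the Hardy--Littlewood maximal operator on $[0,T']$.

\begin{lemma}\label{lem:landau}
Let $\tau>0$ and $1\les b(t,x)\les1$. With all norms taken in $L^\infty(\R^d)$,
\[
\|f(t)\|\les\|f(0)\|+\cM\big(\tau^{-1}\|h\|+\|D_th-bf\|+\tau\|D_tf\|\big)(t).
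\]
\end{lemma}

\begin{proof}
Restrict all functions to a trajectory of $V$. If $t\le\tau$, integrate $D_tf$ from $0$. Otherwise take a bump function $j\ge0$ on $(t-\tau,t)$ with $\int j=1$ and $|j'|\les\tau^{-2}$. Then
\[
f(t)\int jb=-\int j'h-\int j\,(D_th-bf)+\int jb\,(f(t)-f),
\]
and $|f(t)-f|\le\int_{t-\tau}^t\|D_tf\|$ on the support of $j$.
\end{proof}

\section{Elliptic estimates and the pressure}

We drop $t$ from the notation and write $\delta=\eta(x)-y$ for the depth. Let $\dot P=(\pa_t+v\cdot\na_{x,y})P$. We use the following known properties of the solutions of Theorem \ref{thm:local}; see \cite{ABZ} and \cite[Section 6]{WZ}. The field $v$ is the bounded harmonic extension of $U$, and $\|\na_{x,y}v\|_{L^2}\les\|U\|_{H^{1/2}}$. Both $v$ and $P$ are $C^1$ up to $\Sigma$, with bounded gradients. The gradients of $P+gy$ and $\dot P$ lie in $L^2(\Omega)$, and
\begin{equation}\label{Peq}
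\Delta_{x,y}P=-|\na_{x,y}v|^2,\qquad
\Delta_{x,y}\dot P=4\na_{x,y}v:\na_{x,y}^2P+2\operatorname{tr}(\na_{x,y}v)^3,\qquad \dot P|_\Sigma=0 .
\end{equation}
We also use the boundary Schauder estimate \cite[Corollary 8.36]{GT}. If $\Delta_{x,y}u=\dv_{x,y}f$ in a unit neighborhood of a point of a $C^{1+\alpha}$ boundary, then in a smaller neighborhood
\[
\|u\|_{C^{1+\alpha}}\le C\big(\|u\|_{L^\infty}+\|f\|_{C^\alpha}+\|u|_\Sigma\|_{C^{1+\alpha}}\big).
\]

\subsection{The velocity and the pressure}

\begin{lemma}\label{lem:v}
For $0<\beta<1$ and $k\ge0$,
\[
|\na_{x,y}^{k+1}v|\les\|U\|_{C^\beta}\delta^{\beta-k-1},\qquad |\na_{x,y}^kv|\les\delta^{-k-(d+1)/2}.
\]
\end{lemma}

\begin{proof}
The harmonic extension of $U_\la$ has gradient $\les\min(\la,\delta^{-1})\|U_\la\|_{L^\infty}$. This follows from the maximum principle, the Schauder estimate at scale $1/\la$, and the interior estimate. Summing in $\la$ gives the first bound for $k=0$. The others follow from interior estimates and \eqref{energy}.
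\end{proof}

\begin{lemma}\label{lem:barrier}
We have $a\gtrsim1$. Moreover, suppose that $\na_{x,y}u\in L^2(\Omega)$, $u|_\Sigma=0$ and $|\Delta_{x,y}u|\le f(\delta)$ with $f$ nonincreasing. Then $\|\na_{x,y}u\|_{L^\infty}\les\int_0^\infty f$.
\end{lemma}

\begin{proof}
We first record a comparison principle. If $\na_{x,y}u\in L^2$, $u|_\Sigma=0$, $b\ge0$ is Lipschitz and $u-b$ is subharmonic, then $u\le b$. Indeed, $(u-b)_+$ extended by zero is subharmonic. By Hardy's inequality $u/\delta\in L^2$, so the integral of $(u-b)_+^2$ over a ball of radius $R$ is $o(R^2)$. The mean value inequality gives $(u-b)_+=0$.

Let $Y+y$ be the harmonic extension of $\eta$. Then $Y>0$ in $\Omega$, $Y|_\Sigma=0$ and $|Y-\delta|\les1$. By the Schauder estimate $|\na_{x,y}Y|\les1$. We now apply Hopf's argument. Take a regularized distance $\delta_*\approx\delta$ with $|\na_{x,y}\delta_*|\approx1$ and $|\na_{x,y}^2\delta_*|\les\delta^{\e-1}$ near $\Sigma$ (see \cite{Lie}). The function $\delta_*+\delta_*^{1+\e/2}$ is subharmonic in a strip $\{\delta_*<r_0\}$ with $r_0\gtrsim1$. Harnack's inequality gives $Y\gtrsim1$ on $\{\delta_*=r_0\}$. Hence $Y\gtrsim\delta$ in the strip, and $-\pa_yY\gtrsim1$ on $\Sigma$. By the maximum principle $-\pa_yY\gtrsim1$ in $\Omega$, and so $Y\approx\delta$.

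The comparison principle gives $gY-P\le0$, whence $a\gtrsim1$. Next let $b=\int_0^Y\!\int_r^\infty Cf(r'/C)\,dr'dr$ with $C$ large. Then $-\Delta_{x,y}b=Cf(Y/C)|\na_{x,y}Y|^2\ge f(\delta)$, so $|u|\le b\les\delta\int f$. The interior gradient estimate gives $|\na_{x,y}u|\les\int f+\delta f(\delta/2)\les\int f$.
\end{proof}

\begin{proposition}\label{prop:P}
We have $\|\na_{x,y}P\|_{L^\infty}\les1+\|U\|_{C^{(1+\e)/2}}^2$. For $0<\alpha\le\frac13$,
\[
\|a\|_{C^\alpha}+\sup_\Omega\delta^{1-\alpha}|\na_{x,y}^2P|\les\|U\|_{C^{(1+\alpha)/2}}^2+(1+\|\zeta\|_{C^\alpha})\|\na_{x,y}P\|_{L^\infty}.
\]
\end{proposition}

\begin{proof}
For the first bound apply Lemma \ref{lem:barrier} to $P-gY$. By Lemma \ref{lem:v} we may take $f=C\min(\|U\|_{C^{(1+\e)/2}}^2\delta^{\e-1},\delta^{-d-3})$.

For the second let $r^{-\alpha}=1+\|\zeta\|_{C^\alpha}$, $K=r^\alpha\|U\|_{C^{(1+\alpha)/2}}^2$ and $\tilde P=r^{-1}P(r\,\cdot)$. The rescaled surface has slope $\les1$ in $C^\alpha$, and $|\na_{x,y}^k\Delta_{x,y}\tilde P|\les K\delta^{\alpha-1-k}$ for $k=0,1$. Near a boundary point, integrate in $y$ from a horizontal plane at depth $\approx1$. This gives $\Delta_{x,y}\tilde P=\pa_yf$ with $|\na_{x,y}f|\les K\delta^{\alpha-1}$, so that $\|f\|_{C^\alpha}\les K$. The Schauder estimate bounds $\na_{x,y}\tilde P$ in $C^\alpha$ near the boundary by a multiple of $K+\|\na_{x,y}P\|_{L^\infty}$. Interior estimates for $\na_{x,y}\tilde P$ on balls of radius $\approx\delta$ bound $\delta^{1-\alpha}|\na^2_{x,y}\tilde P|$ everywhere by the same quantity. Now scale back.
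\end{proof}

\subsection{A localized Green identity}
In place of the Dirichlet--Neumann operator we use Green's formula against an explicit harmonic function, as in \cite{AFM}. For $\zeta\in\R^d$ and $\xi\ne0$ set
\[
\ell=\sqrt{(1+|\zeta|^2)|\xi|^2-(\zeta\cdot\xi)^2},\qquad \Lambda=\frac{\ell+i\zeta\cdot\xi}{1+|\zeta|^2},\qquad \mathbf r=(i\xi-\zeta\Lambda,\Lambda).
\]
Since $(\ell-i\zeta\cdot\xi)\Lambda=|\xi|^2$, we have
\begin{equation}\label{alg}
\begin{cases}\ell\hat B+i\xi\cdot\hat V=0\\ \hat V+\zeta\hat B=i\xi\hat\Psi\end{cases}
\iff(\hat V,\hat B)=\mathbf r\hat\Psi,\qquad\text{and then}\quad \hat B-\zeta\cdot\hat V=\ell\hat\Psi .
\end{equation}

Let $k$ be the function with Laplace transform $\tilde k(w)=\exp(-w^{1/2}-w^{-1/2})$, $\operatorname{Re}w>0$. On the imaginary axis $\tilde k$ is Schwartz and flat at $0$. Hence $k$ is a real Schwartz function, supported in $[0,\infty)$, with all moments zero. Let $\Gamma_0$ be the fundamental solution of $-\Delta_{x,y}$, and put
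\[
\Gamma(x,y)=\int_0^\infty\Gamma_0(x,y-1-r)k(r)\,dr .
\]
This function is harmonic in every region $\{y\le C|x|\}$. Repeated integration by parts in $r$ shows that it decreases rapidly there, with all derivatives. Therefore
\[
\mathbf K(z,\zeta_1,\zeta_2)=\big(-\na\Gamma-\zeta_2\pa_y\Gamma,\ \pa_y\Gamma-\zeta_2\cdot\na\Gamma\big)(z,\zeta_1\cdot z)
\]
is smooth, and Schwartz in $z$ locally uniformly in $(\zeta_1,\zeta_2)$.

For constant $\zeta$ and $y<0$, the Fourier transform of $z\mapsto\Gamma_0(z,\zeta\cdot z+y)$ is $e^{y\Lambda}/2\ell$ for $\xi\neq0$. So $\Gamma(z,\zeta\cdot z)$ has Fourier transform $e^{-\Lambda}\tilde k(\Lambda)/2\ell$, and applying $\pa_y-\zeta\cdot\na$ to $\Gamma$ multiplies this by $\ell$. It follows that $\hat\Gamma(\zeta,\xi):=\int\Gamma(z,\zeta\cdot z)e^{iz\cdot\xi}dz$ does not vanish for $\xi\ne0$. It also follows that, for $W=(W',W_{d+1})$,
\begin{equation}\label{flat}
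\int\mathbf K(z,\zeta,\zeta)\cdot W(\cdot+z)\,dz=\hat\Gamma(\zeta,D)\big(\ell(\zeta,D)W_{d+1}+\dv W'\big).
\end{equation}

Call a Lipschitz field $W$ on $\R^d$ \emph{admissible} if there is a harmonic $f\in C^1(\overline\Omega)$ with bounded gradient such that $f=W_{d+1}$ and $\pa_yf-\zeta\cdot\na f=-\dv W'$ on $\Sigma$. Constants are admissible. So is $U$, with $f=\pa_y\phi$.

\begin{lemma}
Let $\bar\zeta=\int_0^1\zeta(x+\tau z/\la)d\tau$ and $X_0=(x,\eta(x))$. For admissible $W$,
\begin{equation}\label{green}
\int\mathbf K\big(z,\bar\zeta,\zeta(x+z/\la)\big)\cdot W(x+z/\la)\,dz=0 .
\end{equation}
Furthermore,
\begin{equation}\label{greenP}
\int\Gamma(z,\bar\zeta\cdot z)\,\big(a(1+|\zeta|^2)\big)(x+z/\la)\,dz=\la^d\int_\Omega\Gamma(\la(X-X_0))|\na_{x,y}v|^2dX .
\end{equation}
\end{lemma}

\begin{proof}
Apply Green's formula to $\Gamma(\la(X-X_0))$ and $f$, and integrate the term $\dv W'$ by parts. This gives \eqref{green}. For \eqref{greenP} replace $f$ by $P$, and use $\na_{x,y}P=a(\zeta,-1)$ on $\Sigma$.
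\end{proof}

\section{H\"older estimates of the velocity from the free surface}\label{s:vel}

For $\la\ge2$ let $B_\la^\perp=B_\la-\zeta^\la\cdot V_\la$ and $V_\la^\top=V_\la+\zeta^\la B_\la$.

\begin{lemma}\label{lem:first}
Let $\om,\om'$ be moduli for $\zeta,U$. For every symbol $p$,
\begin{gather}
[p]U_\la=[p\,\mathbf r/\ell]B^\perp_\la+O(\om_\la\om'_\la),\qquad D_t\eta_\la=B_\la^\perp+O(\om_\la\om'_\la),\label{first}\\
D_t\zeta^\la=\na B^\la-\textstyle\sum_k\zeta^\la_k\na V^\la_k+O(\la\om_\la\om'_\la).\label{Dzeta}
\end{gather}
\end{lemma}

\begin{proof}
The last two formulas follow from \eqref{com1} and $\pa_t\eta=B-V\cdot\zeta$. For the first, fix $x$ and put $\zeta_0=\zeta^\la(x)$ and $\Psi_0=\la(\psi-B^\la(x)\eta)$. In this proof a symbol $p$ stands for the multiplier $p(\zeta_0,D/\la)$, and $\sim$ means equality at $x$ up to $O(\om_\la\om'_\la)$.

Use \eqref{green} at a point $x_1$ with $W=U-U^\la(x)$, and replace both slopes in $\mathbf K$ by $\zeta_0$. By \eqref{osc} the error is $\les\br{\la(x_1-x)}^2\om_\la\om'_\la$. Applying $p/\hat\Gamma$ in $x_1$ and using \eqref{flat}, we get $p(\ell B+i\xi\cdot V)\sim0$. From $\na\psi=V+B\zeta$ and \eqref{com1} we get $p(V+\zeta_0B)\sim i\xi p\Psi_0$. Both relations hold for all $p$, so \eqref{alg} gives $pU\sim(p\,\mathbf r/\ell)(B-\zeta_0\cdot V)$. Now replace $p$ by $p\varphi$, and then $\zeta_0\cdot V_\la$ by $\zeta^\la\cdot V_\la$.
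\end{proof}

Set $m_\alpha(t)=1+\|\zeta(t)\|_{C^\alpha}+\|U(t)\|_{C^{1/2+\alpha}}$.

\begin{proposition}\label{prop:vel}
We have $\sup_{t<T}m_\e\les1$ and $\int_0^Tm_{1/4}^2\,dt\les T+M'$.
\end{proposition}

\begin{proof}
We work on $[0,T']$ with $T'<T$, where all the norms below are bounded. Let $\alpha\in\{\e,\frac14\}$ and $k_\alpha=\|U\|_{C^{(1+\alpha)/2}}$. By \eqref{Dzeta},
\begin{equation}\label{Dzeta2}
\|D_t\zeta^\la\|_{L^\infty}\les\la^{1-\beta}\|U\|_{C^\beta}\qquad(\tfrac12\le\beta\le\tfrac56).
\end{equation}
By \eqref{VB} and \eqref{com2}, $D_tU_\la=(-a\zeta,a)_\la+O(k_\alpha^2\la^{-\alpha})$. Hence
\begin{equation}\label{Dperp}
\begin{aligned}
\|D_tB_\la^\perp\|_{L^\infty}&\les\la^{-\alpha}\big(\|(a,a\zeta)\|_{C^\alpha}+k_\alpha^2\big),\\
D_tV_\la^\top&=-(a\zeta)_\la+\zeta^\la a_\la+O(k_\alpha^2\la^{-\alpha}).
\end{aligned}
\end{equation}
Let $K>0$ be a constant. Apply Lemma \ref{lem:landau} with $f=B_\la^\perp$, $h=\eta_\la$, $b=1$ and $\tau=K^{-1}\la^{-1/2}$. Use \eqref{first} with $p=\chi_0$ and $\om_\nu=\nu^{-\e}$. We obtain
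\begin{equation}\label{obs}
\|U\|_{C^{1/2+\alpha}}\les1+\cM\Big(K\|\zeta\|_{C^\alpha}+\|U\|_{C^{1/2+\alpha-\e}}+K^{-1}\big(\|(a,a\zeta)\|_{C^\alpha}+k_\alpha^2\big)\Big).
\end{equation}

First take $\alpha=\e$ and $K=1+\sup_{[0,T']}k_\e$. Proposition \ref{prop:P} gives $\|(a,a\zeta)\|_{C^\e}\les K^2$, so $\|U\|_{C^{1/2+\e}}\les K$. Compare $U$ with $v$ at depth $r$. Lemma \ref{lem:v} gives $\|U\|_{L^\infty}\les r^{-(d+1)/2}+Kr^{1/2}$ for all $r>0$, whence $\|U\|_{L^\infty}\les K^{(d+1)/(d+2)}$. Interpolating, we find $K\les K^\theta$ for some $\theta<1$. Thus $K\les1$. Consequently $m_\e$, $\|a\|_{C^\e}$ and $\|\na_{x,y}P\|_{L^\infty}$ are $\les1$.

Now take $\alpha=\frac14$ and $K=1$, and write $m=m_{1/4}$. Interpolation with $m_\e\les1$ gives, for some $\theta<1$,
\[
\|U\|_{C^{5/8}}^2+\|U\|_{C^{3/4-\e}}+\|\zeta\|_{C^{1/4-\e}}\les m^\theta .
\]
By \eqref{obs} and Proposition \ref{prop:P},
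\[
\|U\|_{C^{3/4}}\les\cM(\|\zeta\|_{C^{1/4}}+m^\theta).
\]
On the other hand, \eqref{Dperp} and \eqref{com1} give $D_tV_\la^\top=-a\zeta_\la+O(m^\theta\la^{-1/4})$. Apply Lemma \ref{lem:landau} with $f=\zeta_\la$, $h=-V_\la^\top$, $b=a$ and $\tau=\la^{-1/2}$, and use \eqref{Dzeta2}. This gives
\[
\|\zeta\|_{C^{1/4}}\les\cM(\|U\|_{C^{3/4}}+m^\theta).
\]
Since $\cM$ is bounded on $L^2$, we conclude that $\int_0^{T'}m^2\les M'+\int_0^{T'}m^{2\theta}$. Young's inequality finishes the proof.
\end{proof}

\section{Second order expansions}\label{s:exp}

\subsection{Frequency envelopes}
For real $r>0$ define, from now on,
\[
\om_r=\min\{m_\e r^{-\e},\ m_{1/4}r^{-1/4},\ m_{1/3}r^{-1/3}\},\qquad \cD=\sum_\la\la^{1/2}\om_\la^2 .
\]
Then $r^\e\om_r$ is nonincreasing, $r^{1/3}\om_r$ is nondecreasing, and $\la^{-1/3}\le\om_\la\les\la^{-\e}$. Splitting the sum at $\la=m_{1/3}^{12}$ gives
\begin{equation}\label{log}
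1\le\cD\les m_{1/4}^2\log(e+m_{1/3}).
\end{equation}
By interpolation $\|U\|_{C^{(1+\alpha)/2}}^2\les m_\alpha$. So, by Proposition \ref{prop:P}, $(\om_\nu)$ is a modulus for $\zeta$ and for $a$, while $(\nu^{-1/2}\om_\nu)$ is one for $U$. Together with Lemma \ref{lem:v} we also get
\begin{equation}\label{int}
|\na_{x,y}v|\les\delta^{-1/2}\om_{1/\delta},\qquad|\na_{x,y}^2P|\les\delta^{-1}\om_{1/\delta}.
\end{equation}

Let $\sigma=s-\frac12>1$ and fix $\sigma_0\in(1,\sigma)$. Put
\[
q_\nu=(\nu\eta_\nu,\nu^{1/2}U_\nu),\qquad N_\la=\sum_\nu\min\{(\nu/\la)^{\sigma+1},(\nu/\la)^{\sigma_0}\}\|q_\nu\|_{L^2}.
\]
For $\sigma_0<\sigma'\le\sigma$ and fixed $C$ we have
\begin{equation}\label{env}
\sum_\la\la^{2\sigma'}N_\la^2\approx\|\eta\|_{H^{\sigma'+1}}^2+\|U\|_{H^{\sigma'+1/2}}^2,\qquad\sum_{\nu\ge\la/C}\frac\nu\la N_\nu\les N_\la .
\end{equation}
We write
\[
f=O_\la(r)\quad\text{if}\quad\|f\|_{L^\infty}\les r\om_\la\ \text{ and }\ \|f\|_{L^2}\les rN_\la .
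\]
For example, $q_\la=O_\la(1)$.

\subsection{The coefficients}
Let $\pa V$ be the matrix $(\pa V)_{kj}=\pa_jV_k$. For $\mu\ge2$ define a real matrix by
\[
(Z_\mu)_{kj}=[\,i\xi_j\chi_0\mathbf r_k/\ell\,]\,\mu\eta_\mu,
\]
where the bracket is taken at scale $\mu$. Then $Z_\mu=O(\om_\mu)$ and $\na Z_\mu=O(\mu\om_\mu)$. By \eqref{osc} and \eqref{Dzeta}, commuting $D_t$ with the bracket produces an error $O(\mu^{1/2}\om_\mu^2)$. Hence \eqref{first} gives
\begin{equation}\label{DZ}
D_tZ_\mu=\pa V_\mu+O(\mu^{1/2}\om_\mu^2).
\end{equation}
Our substitute for the deformation gradient, and the full set of coefficients, are
\[
F^\la=e^{Z_\la}e^{Z_{\la/2}}\cdots e^{Z_2},\qquad c^\la=(\zeta^\la,a^\la,F^\la),\qquad c=(\zeta,a,F)=\lim_{\la\to\infty}c^\la .
\]
For $\la=1$ the product is the identity. Since $\sum\om_\mu\les1$, the matrices $F^\la$ and their inverses are bounded, and
\begin{equation}\label{cosc}
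|c-c^\la|+\la^{-1}|\na c^\la|\les\om_\la,\qquad|c(x+z/\la)-c(x)|\les\br z\om_\la .
\end{equation}
There is therefore $\la_0\les1$ such that, for $\la\ge\la_0$, the $c^\la$ lie in a fixed compact set on which $a>0$ and $F$ is invertible. Symbols need only be defined near this set, and we extend them by a cut-off in $c$.

\begin{lemma}\label{lem:Dc}
Up to errors $O(\cD)$,
\[
D_t^\la\zeta^\la=\na B^\la-\textstyle\sum_k\zeta_k^\la\na V_k^\la,\qquad D^\la_ta^\la=a^\la\dv V^\la,\qquad D^\la_tF^\la=\pa V^\la F^\la .
\]
\end{lemma}

\begin{proof}
By \eqref{cosc}, $(D_t-D_t^\la)c^\la=O(\la^{1/2}\om_\la^2)$, so either derivative may be used. The first formula is \eqref{Dzeta}.

By \eqref{Peq}, \eqref{int} and Lemma \ref{lem:v}, $|\Delta_{x,y}\dot P|$ is $\les\delta^{-3/2}\om_{1/\delta}^2$ for $\delta\le1$, and $\les\delta^{-2}$ for $\delta\ge1$. Lemma \ref{lem:barrier} gives $\na_{x,y}\dot P=O(\cD)$. Integrate the identity
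\[
(\pa_t+v\cdot\na_{x,y})\pa_yP=\pa_y\dot P-\pa_yv\cdot\na_{x,y}P
\]
along trajectories tending to $\Sigma$. On $\Sigma$ we have $\pa_yv\cdot\na_{x,y}P=a\dv V$. Hence $D_ta=a\dv V+O(\cD)$. The second formula follows by applying \eqref{com2} to $V\cdot\na a$ and to $a\dv V$.

Finally let $R_\mu=(D_tF^\mu)(F^\mu)^{-1}-\pa V^\mu$, so that $R_1=O(1)$. By \eqref{DZ} and $\pa V^\mu=O(\mu^{1/2}\om_\mu)$,
\begin{align*}
R_\mu&=(D_te^{Z_\mu})e^{-Z_\mu}+e^{Z_\mu}(R_{\mu/2}+\pa V^{\mu/2})e^{-Z_\mu}-\pa V^\mu\\
&=e^{Z_\mu}R_{\mu/2}e^{-Z_\mu}+O(\mu^{1/2}\om_\mu^2).
\end{align*}
Iterating and using $\sum\om_\mu\les1$, we get $R_\la=O(\cD)$.
\end{proof}

\subsection{Linear and quadratic terms}
Quadratic terms are too large to be treated as errors, but we need only their general shape. Let $\Av_rf$ denote any function of the form
\[
x\mapsto\int b(c(x),z)f(x+z/r)\,d\pi(z),\qquad\sup_z\|b(\cdot,z)\|_{C^1}\le1,\quad\int\br z^kd\pi\le C_k\ \ (k\ge0).
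\]
The coefficient $b$, which may be a matrix, and the positive measure $\pi$ do not depend on time. They may depend on the frequencies involved, but the constants $C_k$ may not.

\begin{definition}
At a given scale $\la$, the classes $\cL$, $\cH$ and $\cQ$ consist of the functions of the following forms:
\begin{align*}
\cL:&\quad\sum_{\mu\le\la}\frac\mu\la\Av_\mu q_\mu+\sum_{\mu>\la}\Av_\la q_\mu+O(\om_\la^2),\\
\cH:&\quad\sum_{\nu\ge\la/C}\Av_\la q_\nu+O_\la(\om_\la),\\
\cQ:&\quad\text{finite sums of }\int L_zH_z\,d\pi(z)+O_\la(\om_\la^2),\qquad L_z\in\cL,\ H_z\in\cH .
\end{align*}
In the last line $z$ is a finite-dimensional parameter and $\pi$ is as above. Bounds for objects that depend on such a parameter are always allowed to grow polynomially in it.
\end{definition}

Elements of $\cL$, $\cH$, $\cQ$ are respectively $O(\om_\la)$, $O_\la(1)$, $O_\la(\om_\la)$. By \eqref{cosc}, each class is stable under multiplication by smooth functions of $c^\la$ and under translation by $z/\la$. We write $f\equiv f'$ if $f-f'\in\cQ$.

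\begin{lemma}\label{lem:cL}
The functions $\la^{-1}\na c^\la$ and $c^\la(\cdot+z/\la)-c^\la$ belong to $\cL$.
\end{lemma}

\begin{proof}
We claim that $\na\zeta_\mu$, $\na Z_\mu$ and $\na a_\mu$ have the form $\mu\Av_\mu q_\mu+O(\mu\om_\mu^2)$. For the first two this follows from the definitions. For $a_1$ it is trivial, since $\om_1\ge1$. Let $\mu\ge2$. By \eqref{int}, the right side of \eqref{greenP} at scale $\mu$ is
\[
\les\int_0^\infty\br{\mu\delta}^{-1}\om_{1/\delta}^2\,\frac{d\delta}\delta\les\om_\mu^2 .
\]
Expand the left side, at a point $x_1$, to first order around $(\zeta_0,a_0)=(\zeta^\mu,a^\mu)(x)$. The remainder is $\les\br{\mu(x_1-x)}^2\om_\mu^2$. Up to a constant, the rest is $(1+|\zeta_0|^2)\hat\Gamma(\zeta_0,D/\mu)a$ plus a smooth multiplier in $D/\mu$ applied to $\zeta$. Apply the multiplier $i\xi\varphi/((1+|\zeta_0|^2)\hat\Gamma)$ at scale $\mu$ and evaluate at $x_1=x$. This proves the claim.

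Differentiating the product $F^\la$ gives $\na F^\la=\sum_{2\le\mu\le\la}\big((\na Z_\mu)F+O(\mu\om_\mu^2)\big)$. Since $\sum_{\mu\le\la}\mu\om_\mu^2\les\la\om_\la^2$, we get $\la^{-1}\na c^\la\in\cL$. Integration along a segment gives the second assertion.
\end{proof}

\subsection{Increments}
Fix $\la\ge\la_0$. For a base point $x$ put $\zeta_0=\zeta^\la(x)$, and consider the following functions of $z\in\R^d$:
\begin{gather*}
\eta'=\la\big(\eta(x+z/\la)-\eta^\la(x)\big)-\zeta_0\cdot z,\qquad\zeta'=\na_z\eta'=\zeta(x+z/\la)-\zeta_0,\\
U'=\la^{1/2}\big(U(x+z/\la)-U^\la(x)\big)=\bar U+\tilde U,\qquad\bar U=\la^{-1/2}z\cdot\na U^\la(x).
\end{gather*}
Spatial derivatives of these functions are taken in $z$. The linear part $\bar U=(\bar V,\bar B)$ has coefficients
\begin{equation}\label{barU}
\na\bar U=\sum_{\mu\le\la}(\mu/\la)^{1/2}\Av_\mu q_\mu=O(\om_\la).
\end{equation}
The weights here are larger than those allowed in $\cL$, so $\bar U$ must be tracked exactly.

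An \emph{increment} is a component of $\eta'$, $\zeta'$ or $\tilde U$, a translate in $z$ of such a component, or a mean of translates along a segment. For a symbol $p$ and a function $f(x,z)$ set
\[
\br{p,f}(x)=\big(p(c^\la(x),D_z)f(x,\cdot)\big)(0)=\int K_p(c^\la(x),z)f(x,z)\,dz .
\]
This vanishes when $f$ is a polynomial in $z$, and
\begin{equation}\label{zj}
\br{p,z_jf}=\br{-i\pa_{\xi_j}p,f}.
\end{equation}

\begin{lemma}\label{lem:inc}
Let $e,f,h$ be increments. Let $\Phi$ be a smooth function of $\zeta_0$ and of finitely many increments formed from $\zeta'$. Then
\[
\br{p,e}\in\cH,\qquad\br{p,ef}\in\cQ,\qquad\br{p,\Phi\,efh}=O_\la(\om_\la^2).
\]
The bounds are polynomial in the lengths of the translations and linear in a $C^k$ norm of $\Phi$.
\end{lemma}

\begin{proof}
Define $e^\nu$ by replacing $(\eta,U)(x+z/\la)$ with $(\eta^\nu,U^\nu)(x+z/\la)$, leaving the subtracted polynomial unchanged. For $\nu=\frac12$, replace it with $0$. Let $e_\nu=e^\nu-e^{\nu/2}$. For $\nu\gtrsim\la$ we have $e_\nu(z)=\Av_\la q_\nu$. Taylor's formula, applied to each block of frequency $\mu\le\la$, gives $e^\la(z)=\sum_{\mu\le\la}(\mu/\la)\Av_\mu q_\mu$. Hence $e(z)\in\cL$.

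Let $\nu_0=\max(\la/C,\frac12)$ with $C$ a large power of $2$. Then $e^{\nu_0}(z)\in\cL$ and $(e-e^{\nu_0})(z)\in\cH$. The spectra in $z$ of $e^{\nu_0}$ and of $e^{\nu_0}f^{\nu_0}$ miss the support of $p$. The first two assertions follow, since
\[
ef-e^{\nu_0}f^{\nu_0}=(e-e^{\nu_0})f+e^{\nu_0}(f-f^{\nu_0}).
\]

For the third we use Meyer's telescoping argument. The monotonicity properties of $\om$ give
\[
|e^\nu|\les\br z^2\om_\la\quad(\nu\ge\la),\qquad|\na^k_ze^\nu|\les\br z^2(\nu/\la)^{k-2}\om_\la\quad(\nu\le\la,\ k\ge0).
\]
The truncated arguments of $\Phi$ are bounded, and their derivatives of order $k$ are $O((\nu/\la)^k)$. Let $G^\nu$ be the product $\Phi\,efh$ with every increment truncated at $\nu$. For $\nu=\frac12$ it is a polynomial in $z$. Thus
\[
\br{p,\Phi\,efh}=\sum_{\nu\ge1}\br{p,G^\nu-G^{\nu/2}}.
\]
Each term of $G^\nu-G^{\nu/2}$ contains one block such as $e_\nu$ and at least two truncated increments. We estimate the block in $L^2_x$ or $L^\infty_x$ and everything else in $L^\infty_x$. The terms with $\nu>\la$ sum to $O_\la(\om_\la^2)$. For $\nu\le\la$ use $\br{p,G}=\br{|\xi|^{-2n}p,(-\Delta_z)^nG}$. This gives $O_\la((\nu/\la)^{2n-C}\om_\la^2)$ with $C$ independent of $n$, which is summable for large $n$.
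\end{proof}

Call a product \emph{cubic} if it has at least three factors, each of which is an increment or a component of $\bar U$ or $\na\bar U$. By \eqref{barU}, \eqref{zj} and the lemma, $\br{p,G}=O_\la(\om_\la^2)$ for every cubic product $G$.

\section{The good unknown and symmetrization}\label{s:sym}

We keep the notation of the last subsection and define
\[
\psi'=\la^{3/2}\big(\psi-B^\la(x)\eta\big)(x+z/\la),\qquad\Psi=\psi'-\bar B\eta',\qquad h[p]=\br{p,\eta'},\qquad w[p]=\br{p,\Psi}.
\]
Write $\simeq$ for equality modulo polynomials in $z$. From $\na\psi=V+B\zeta$ we get
\begin{equation}\label{gradPsi}
\na\Psi\simeq\tilde V+\zeta_0\tilde B-\eta'\na\bar B+\tilde B\zeta' .
\end{equation}
Consequently
\[
h[p]=[p]\,\la\eta,\qquad w[p]=\br{-i|\xi|^{-2}p\,\xi\,\cdot\,,\ \tilde V+\zeta_0\tilde B}+O_\la(\om_\la).
\]
Both belong to $\cH$. Freezing the coefficients in these expressions by \eqref{cosc}, we find
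\begin{equation}\label{comp}
[p']h[p]=h[p'p]+O_\la(\om_\la),\qquad[p']w[p]=w[p'p]+O_\la(\om_\la).
\end{equation}

\begin{lemma}\label{lem:sym}
Let $p_1,p_2$ be real and even in $\xi$. Then
\[
\int h[p_1]w[p_2]\,dx-\int h[p_1p_2]w[\chi_0]\,dx
\]
is a sum of integrals $\int QH\,dx$ with $Q\in\cQ$ and $H\in\cH$.
\end{lemma}

\begin{proof}
Modulo polynomials, $\la^{-3/2}\Psi$ is $\psi$ minus the product of $\eta$ with the first order Taylor polynomial of $B^\la$ at the base point. Move the base point from $x$ to $x+z_1/\la$, keeping the same physical point $x+z/\la$. Then $\Psi$ changes, modulo polynomials, by $\eta'$ times an affine function of $z$. The coefficients of this affine function are integrals of $\la^{-3/2}\na^2B^\la$ along a segment, so they lie in $\cL$. Therefore $w[\chi_0](x+z_1/\la)\equiv(\chi_0(D_z)\Psi)(z_1)$, and hence $[p_2]w[\chi_0]\equiv w[p_2]$.

It remains to apply the transpose of $[p_2]$ to $h[p_1]=[p_1]h[\chi_0]$. Since $K_{p_2}$ is even, the result is
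\[
\iint K_{p_2}(c_z,z)K_{p_1}(c_z,z')\,h[\chi_0]\big(x+(z+z')/\la\big)\,dz\,dz',\qquad c_z=c^\la(x+z/\la).
\]
Expand the kernels to first order in $c_z-c^\la(x)$, which lies in $\cL$ by Lemma \ref{lem:cL}. We obtain $h[p_1p_2]$ modulo $\cQ$.
\end{proof}

The next proposition is the paralinearization of the Dirichlet--Neumann operator modulo $\cQ$.

\begin{proposition}\label{prop:DN}
For every symbol $p$,
\[
\br{p,\tilde U}=w[p\,\mathbf r]+O_\la(\om_\la),\qquad\br{p,\tilde B-\zeta_0\cdot\tilde V}\equiv w[\ell p]-(\dv\bar V)h[p].
\]
\end{proposition}

\begin{proof}
Define $\mathbf s=(\mathbf s',\mathbf s_{d+1})=O(\om_\la)$ by the invertible linear system
\[
\mathbf s'+\mathbf s_{d+1}\zeta_0=\na\bar B,\qquad\mathbf s_{d+1}-\zeta_0\cdot\mathbf s'=-\dv\bar V .
\]
In the rescaled variables the surface is $y=\zeta_0\cdot z+\eta'(z)$. The field $\bar U+\mathbf s\eta'$ is admissible for it, with $f=\mathbf s\cdot(z,y)$. Since $U'$ is admissible, so is $U^*=\tilde U-\mathbf s\eta'$. By \eqref{green}, for every $z$,
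\[
\int\mathbf K\Big(z',\ \zeta_0+\int_0^1\zeta'(z+\tau z')d\tau,\ \zeta_0+\zeta'(z+z')\Big)\cdot U^*(z+z')\,dz'=0 .
\]
Expand $\mathbf K$ around $(z',\zeta_0,\zeta_0)$ to first order, with integral remainder, and apply $\br{p/\hat\Gamma,\cdot}$. All coefficients decrease rapidly in $z'$. By Lemma \ref{lem:inc}, the linear term and the remainder contribute elements of $\cQ$. So \eqref{flat} gives
\[
\br{p,\ell(\zeta_0,D_z)B^*+\dv V^*}\equiv0 .
\]
By \eqref{gradPsi} we also have $\br{p,V^*+\zeta_0B^*}\equiv w[i\xi p]$. Both relations hold for all $p$. Hence \eqref{alg} yields $\br{p,U^*}\equiv w[p\,\mathbf r]$ and $\br{p,B^*-\zeta_0\cdot V^*}\equiv w[\ell p]$. Now substitute $\tilde U=U^*+\mathbf s\eta'$.
\end{proof}

Let $\mathsf D=\la^{-1/2}D_t^\la$. Define a vector field in the variables $(c,\xi)=(\zeta,a,F,\xi)$ by
\[
X=\Big(\na\bar B-\sum_k\zeta_k\na\bar V_k\Big)\cdot\pa_\zeta+a(\dv\bar V)\pa_a+(\pa\bar V\,F):\pa_F-\sum_{j,k}(\pa_j\bar V_k)\xi_k\pa_{\xi_j}.
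\]
Thus $Xp$ is a linear combination of symbols whose coefficients are the entries of $\na\bar U$. We extend $h[\cdot]$ and $w[\cdot]$ linearly to such combinations. The reason for introducing $F$ is the identity
\begin{equation}\label{XF}
X(F^T\xi)=0 .
\end{equation}

\begin{proposition}\label{prop:evol}
Up to errors $O_\la(\la^{-1/2}\cD)$,
\[
\mathsf Dh[p]\equiv w[\ell p]+h[Xp]-(\dv\bar V)h[p],\qquad\mathsf Dw[p]\equiv-h[ap]+w[Xp].
\]
\end{proposition}

\begin{proof}
Let $\mathsf D$ act on $(t,x)$ with $z$ fixed. By Lemma \ref{lem:Dc} and \eqref{zj}, for $f=\eta'$ or $f=\Psi$,
\begin{equation}\label{Dbr}
\mathsf D\br{p,f}=\br{Xp,f}+\br{p,\mathsf Df+\bar V\cdot\na f}+O_\la(\la^{-1/2}\cD).
\end{equation}
Equations \eqref{zcs} and $\na\psi=V+B\zeta$ give
\begin{align*}
\mathsf D\eta'&\simeq\tilde B-\zeta_0\cdot\tilde V-\bar V\cdot\zeta'-\tilde V\cdot\zeta',\\
\mathsf D\psi'&\simeq-(g+D_t^\la B^\la)\eta'-\tfrac12|V'|^2+\tfrac12B'^2-B'V'\cdot(\zeta_0+\zeta').
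\end{align*}
The formula for $h$ follows from the first line, Lemma \ref{lem:inc} and Proposition \ref{prop:DN}.

By \eqref{VB} and \eqref{com2},
\[
g+D^\la_tB^\la=a^\la+O(\om_\la^2),\qquad\mathsf D\bar B=z\cdot\big(\la^{-1}\na a^\la+O(\om_\la^2)\big).
\]
So $\br{p,(\mathsf D\bar B)\eta'}\in\cQ$ by Lemma \ref{lem:cL}. In $\mathsf D\Psi=\mathsf D\psi'-(\mathsf D\bar B)\eta'-\bar B\,\mathsf D\eta'$ we may also discard polynomials, cubic products and products of two increments. What remains is
\begin{multline*}
-a^\la\eta'-\bar V\cdot\tilde V+\bar B\tilde B-\bar B\,\zeta_0\cdot\tilde V-\tilde B\,\zeta_0\cdot\bar V-\bar B(\tilde B-\zeta_0\cdot\tilde V)\\
=-a^\la\eta'-\bar V\cdot(\tilde V+\zeta_0\tilde B).
\end{multline*}
By \eqref{gradPsi}, this equals $-a^\la\eta'-\bar V\cdot\na\Psi$ up to polynomials and cubic products. We conclude by \eqref{Dbr}.
\end{proof}

To diagonalize the system, set
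\[
\gamma=(a\ell)^{1/2},\qquad\varrho=(a/\ell)^{1/4},\qquad u^\pm[p]=h[\varrho p]\pm iw[\varrho^{-1}p],\qquad\beta=X\log\varrho-\tfrac12\dv\bar V .
\]
Since $\ell\varrho=\gamma/\varrho$ and $a/\varrho=\gamma\varrho$, Proposition \ref{prop:evol} becomes
\begin{equation}\label{ueq}
\big(\mathsf D+\tfrac12\dv\bar V\big)u^\pm[p]\equiv\mp iu^\pm[\gamma p]+u^\pm[Xp]+u^\mp[\beta p]+O_\la(\la^{-1/2}\cD).
\end{equation}

\section{Energy estimates}\label{s:en}

\subsection{The normal form}
Let $\iota\in\{+,-\}$. A \emph{wave of sign $\iota$, frequency $\la$ and defect $\rho$} is a function $f=O_\la(1)$ with spectrum in $\{\la/C\le|\xi|\le C\la\}$ such that
\[
D_tf+\iota\,i\gamma(c,D)f=O_\la(\rho).
\]
Here $\gamma(c,D)f(x)=(\gamma(c(x),D)f)(x)$. Let $r\les\la$ be dyadic. By \eqref{osc} and \eqref{cosc}, the translate $f(\cdot+z/r)$ is again a wave, with defect
\begin{equation}\label{transl}
\rho+\br z\,\la r^{-1/2}\om_r .
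\end{equation}

\begin{lemma}\label{lem:wave}
Up to $O_\la(\om_\la)$, the function $u^\pm[p]$ is a wave of sign $\pm$, frequency $\la$ and defect $\la^{1/2}\om_\la+\cD$. Up to the same error, $q_\la$ is a sum of two such waves. For $\la<\la_0$ the latter statement holds with both waves zero.
\end{lemma}

\begin{proof}
Let $f=\chi_0(D/\la)u^\pm[p]$. By \eqref{comp}, $f=u^\pm[p]+O_\la(\om_\la)$. An integration by parts in the commutator and \eqref{osc} give $D_tf=\chi_0(D/\la)D_t^\la u^\pm[p]+O_\la(\la^{1/2}\om_\la)$. By \eqref{ueq} and \eqref{comp} this equals $\mp i\gamma(c,D)f+O_\la(\la^{1/2}\om_\la+\cD)$.

By Proposition \ref{prop:DN}, $q_\la=(h[\varphi],w[\varphi\mathbf r])+O_\la(\om_\la)$, and the main term has the form $u^+[p_+]+u^-[p_-]$. For $\la<\la_0$ it suffices to note that $\om_\la\gtrsim1$.
\end{proof}

\begin{lemma}\label{lem:NF}
Let $f_1,f_2,f_3$ be waves of signs $\iota_j$, frequencies $\la_0\le\la_1\le\la_2\le\la_3$, and common defect $\rho\ge\la_3^{1/2}\om_{\la_1}+\cD$. Let
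\[
I=\int b(c)f_1f_2f_3\,dx,\qquad \|b\|_{C^1}\le1,\qquad \Pi=\om_{\la_i}N_{\la_j}N_{\la_k},
\]
where $(i,j,k)$ is any permutation of $(1,2,3)$. If $\la_3\gg\la_2$, then $|I|\les\om_{\la_1}\Pi$. Otherwise
\[
I=\frac{dJ}{dt}+O(\rho\Pi/\Theta),\qquad|J|\les\Pi/\Theta,
\]
where $\Theta=\la_3^{1/2}$ if $\iota_2=\iota_3$, and $\Theta=\la_1^{1/2}$ if $\iota_2\ne\iota_3$.
\end{lemma}

\begin{proof}
For $\mathfrak m(c,\xi_1,\xi_2)=\iint K(c,z_1,z_2)e^{iz_1\cdot\xi_1/\la_1+iz_2\cdot\xi_2/\la_2}dz_1dz_2$, put
\[
\mathcal T(\mathfrak m)=\iiint K(c^{\la_1}(x),z_1,z_2)f_1(x+z_1/\la_1)f_2(x+z_2/\la_2)f_3(x)\,dz_1dz_2dx .
\]
We need one rule. Suppose that $f_3$ is replaced by $p(c,D/\la_3)f_3$ with $p$ an even symbol. Write this operator as an integral of translates by $z_3/\la_3$, and change $x$ to $x-z_3/\la_3$. Then replace every coefficient by $c^{\la_1}(x)$, at a relative cost $\br{z_3}\om_{\la_1}$. The effect is to multiply $\mathfrak m$ by $p(c,(\xi_1+\xi_2)/\la_3)$. In particular, $f_j=\chi_0(D/\la_j)f_j$ gives
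\[
I=\mathcal T(\mathfrak m_0)+O(\om_{\la_1}\Pi),\qquad\mathfrak m_0=b(c)\chi_0\Big(\frac{\xi_1}{\la_1}\Big)\chi_0\Big(\frac{\xi_2}{\la_2}\Big)\chi_0\Big(\frac{\xi_1+\xi_2}{\la_3}\Big).
\]
If $\la_3\gg\la_2$, then $\mathfrak m_0=0$ and we are done.

Let $\la_3\approx\la_2$, and set $\Xi=\iota_1\gamma(c,\xi_1)+\iota_2\gamma(c,\xi_2)+\iota_3\gamma(c,\xi_1+\xi_2)$. The function $\gamma^2$ is a norm in $\xi$. Its three values $r_1\le r_2\le r_3$ therefore satisfy $r_3\le r_1+r_2$, and
\[
|\Xi|\ge\sqrt{r_1}+\sqrt{r_2}-\sqrt{r_3}\ge\tfrac12\sqrt{r_1}\gtrsim\la_1^{1/2}\quad\text{on the support of }\mathfrak m_0 .
\]
If $\iota_2=\iota_3$ and $\la_1\ll\la_3$, clearly $|\Xi|\gtrsim\la_3^{1/2}$. Thus $|\Xi|\gtrsim\Theta$ in all cases. All derivatives of $\Xi$ in $(c,\xi_1/\la_1,\xi_2/\la_2)$ are $O(\Theta)$. For opposite signs this holds because $\gamma(c,\xi_2)-\gamma(c,\xi_1+\xi_2)$ and its derivatives are $O(\la_1\la_2^{-1/2})$. So the kernel of $\mathfrak m=i\mathfrak m_0/\Xi$ and its first derivatives in $c$ are $\Theta^{-1}$ times rapidly decreasing functions. Hence $J=\mathcal T(\mathfrak m)$ satisfies $|J|\les\Pi/\Theta$.

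Differentiate $J$ by the formula $\frac d{dt}\int G\,dx=\int(D_t^{\la_3}G+G\dv V^{\la_3})dx$ and the Leibniz rule. Both $\dv V^{\la_3}$ and $D_t^{\la_3}c^{\la_1}$ are $O(\rho)$, the latter by Lemma \ref{lem:Dc}. By \eqref{transl}, the translated factors are waves with defect $\les\br{z_j}\rho$. On each of the three factors, therefore, $D_t^{\la_3}$ acts as $-\iota_j\,i\gamma(c,D)$ up to $O_{\la_j}(\rho)$. Freezing $c$ in the first two factors, and using the rule for the third, has relative cost $\la_3^{1/2}\om_{\la_1}\le\rho$. We obtain
\[
\frac{dJ}{dt}=\mathcal T(-i\Xi\mathfrak m)+O(\rho\Pi/\Theta)=\mathcal T(\mathfrak m_0)+O(\rho\Pi/\Theta).
\]
Since $\om_{\la_1}\le\rho/\Theta$, the lemma follows.
\end{proof}

Call a function of time \emph{removable} at scale $\la$ if it equals $\frac{dJ}{dt}+O(\cD N_\la^2)$ with $|J|\les\om_\la N_\la^2$. The identity is understood after integration in time.

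\begin{proposition}\label{prop:rem}
Let $Q\in\cQ$, $H\in\cH$, and let $p,p'$ be symbols. Then
\[
\la^{1/2}\int QH\,dx\qquad\text{and}\qquad\la^{1/2}\int(\na\bar U)\,u^-[p]\,u^-[p']\,dx
\]
are removable.
\end{proposition}

\begin{proof}
Consider the first integral. The remainders in the definitions of $\cL,\cH,\cQ$ contribute $O(\la^{1/2}\om_\la^2N_\la^2)=O(\cD N_\la^2)$. Write $\underline\mu=\min(\mu,\la)$. What is left is a sum, over all $\mu$ and over $\nu\ge\nu'\gtrsim\la$, of the terms
\[
\la^{-1/2}\underline\mu\int b(c)\,q_\mu(x+z/\underline\mu)\,q_\nu(x+z'/\la)\,q_{\nu'}(x+z''/\la)\,dx .
\]
They are integrated in $(z,z',z'')$ against measures with bounded moments. We may therefore ignore polynomial factors in these variables.

Let $\Pi=\om_\mu N_\nu N_{\nu'}$. Replacing each $q$ by waves, as in Lemma \ref{lem:wave}, changes the integral by $O(\om_{\underline\mu}\Pi)$. If the largest frequency is much greater than the other two, the integral itself is $O(\om_{\underline\mu}\Pi)$ by Lemma \ref{lem:NF}. Otherwise all three frequencies are $\les\nu$. By \eqref{transl}, Lemma \ref{lem:NF} then applies with $\rho\approx\nu\la^{-1/2}\om_{\underline\mu}+\cD$ and $\Theta\gtrsim\underline\mu^{1/2}$. In all cases the term equals $\frac{dJ}{dt}+R$ with
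\begin{equation}\label{JR}
|J|\les(\underline\mu/\la)^{1/2}\Pi,\qquad|R|\les\frac\nu\la\,\underline\mu^{1/2}\om_{\underline\mu}\Pi+\cD(\underline\mu/\la)^{1/2}\Pi .
\end{equation}
These bounds are summed by \eqref{env} together with
\[
\sum_\mu(\underline\mu/\la)^{1/2}\om_\mu\les\om_\la,\qquad\sum_\mu\underline\mu^{1/2}\om_{\underline\mu}\om_\mu\les\cD .
\]

By \eqref{barU}, the second integral is $\sum_{\mu\le\la}\mu^{1/2}\int(\Av_\mu q_\mu)u^-[p]u^-[p']\,dx$. Let $\Pi=\om_\mu N_\la^2$. Replacing the three factors by waves changes the term of index $\mu$ by $O(\mu^{1/2}\om_\mu\Pi)$. The two waves of frequency $\la$ have the same sign. So Lemma \ref{lem:NF} applies with $\Theta=\la^{1/2}$ and $\rho\approx\la^{1/2}\om_\mu+\cD$. This gives \eqref{JR} again, with $\nu=\nu'=\la$.
\end{proof}

\subsection{The Sobolev estimate}
Let $\cE=\|\eta\|_{H^{s+1/2}}+\|U\|_{H^s}$.

\begin{proposition}\label{prop:energy}
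For $t<T$ we have $\cE(t)^2\les1+\int_0^t\cD\,\cE^2\,dt'$.
\end{proposition}

\begin{proof}
Take $p(c,\xi)=\varphi(F^T\xi)$. This symbol is real and even, and $Xp=0$ by \eqref{XF}. For $\la\ge\la_0$ let $u_{(\la)}=u^+[p]$ at scale $\la$. Its complex conjugate is $u^-[p]$. By \eqref{ueq}, for some $Q\in\cQ$,
\begin{align*}
\frac12\frac d{dt}\|u_{(\la)}\|_{L^2}^2={}&\la^{1/2}\int\big(h[\varrho p]\,w[\gamma p/\varrho]-h[\gamma\varrho p]\,w[p/\varrho]\big)dx\\
&+\la^{1/2}\operatorname{Re}\int\big(u^-[\beta p]+Q\big)u^-[p]\,dx+O(\cD N_\la^2).
\end{align*}
In the first integral the two products of symbols both equal $\gamma p^2$. So the main terms given by Lemma \ref{lem:sym} cancel. Since $\beta$ is linear in $\na\bar U$, Proposition \ref{prop:rem} shows that the whole right side is removable. Hence
\begin{equation}\label{block}
\|u_{(\la)}(t)\|_{L^2}^2\les N_\la(0)^2+\la^{-\e}N_\la(t)^2+\int_0^t\cD N_\la^2\,dt' .
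\end{equation}

Next we recover $q_\nu$, for $\nu\ge C\la_0$. On its spectrum we have $\sum_{\la\approx\nu}\varphi(F(x)^T\xi/\la)=1$, with a bounded number of terms. By \eqref{cosc}, $q_\nu=\sum_{\la\approx\nu}[p]q_\nu+O_\nu(\om_\nu)$, where each bracket is taken at scale $\la$. By Proposition \ref{prop:DN} and \eqref{comp}, there are symbols $p_\pm$, depending only on $\nu/\la$, such that
\[
[p]q_\nu=\sum_\pm u^\pm[p_\pm p]+O_\nu(\om_\nu)=\sum_\pm[p_\pm]u^\pm[p]+O_\nu(\om_\nu).
\]
Therefore $\|q_\nu\|_{L^2}\les\sum_{\la\approx\nu}\|u_{(\la)}\|_{L^2}+\nu^{-\e}N_\nu$. For $\nu<C\la_0$ the last term alone is an upper bound. Combining this with \eqref{block} and \eqref{env}, we get, for some $s'<s$,
\[
\cE(t)^2\les1+\|\eta(t)\|_{H^{s'+1/2}}^2+\|U(t)\|_{H^{s'}}^2+\int_0^t\cD\,\cE^2dt' .
\]
By \eqref{energy}, $\|\eta\|_{L^2}\les1$ and $\|U\|_{L^2}^2\le2\|v\|_{L^2}\|\pa_yv\|_{L^2}\les\cE$. By interpolation the two lower order norms are $\les1+\cE^\theta$ with $\theta<1$, and they can be absorbed.
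\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor}}

\subsection{Proof of Theorem \ref{thm:main}}
The lower bound for $a$ is in Lemma \ref{lem:barrier}. By Sobolev embedding, $m_{1/3}\les1+\cE$. So \eqref{log} and Proposition \ref{prop:energy} give
\[
\cE(t)^2\le C+C\int_0^tm_{1/4}^2\,\cE^2\log(e+\cE)\,dt' .
\]
By Proposition \ref{prop:vel} and the logarithmic Gronwall inequality, $\cE\le\exp(Ce^{C(T+M')})$ on $[0,T)$. The identity $\na\psi=V+B\zeta$ bounds $\na\psi$ in $H^{s-1/2}$, and \eqref{zcs} bounds $\pa_t\psi$ in $L^2$. This gives the stated bound for $E_s$. Theorem \ref{thm:local}, applied at a time close to $T$, continues the solution. \qed

\subsection{Proof of Corollary \ref{cor}}
Part (a) is immediate. For the other two parts, suppose that $\zeta$ is bounded and that $\kappa$ is bounded in $L^p$ on unit balls, with $d<p<\infty$. If $p=\infty$, take any large finite exponent. We have
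\[
\sum_{i,j}A_{ij}(\zeta)\pa_i\pa_j\eta=\kappa,\qquad\sum_{i,j}\pa_i\big(A_{ij}(\zeta)\pa_j\zeta_k\big)=\pa_k\kappa,\qquad A_{ij}=\frac{(1+|\zeta|^2)\delta_{ij}-\zeta_i\zeta_j}{(1+|\zeta|^2)^{3/2}},
\]
and the matrix $A$ is uniformly elliptic. As in \cite[Section 9]{WZ}, the De Giorgi--Nash estimate \cite[Theorem 8.24]{GT} for the second equation bounds some H\"older norm of $\zeta$. The coefficients of the first equation are then uniformly continuous. The interior $W^{2,p}$ estimate \cite[Theorem 9.11 and Lemma 9.16]{GT} and Morrey's inequality bound $\|\zeta\|_{C^{1-d/p}}$.

If $p\ge4d/3$, then $1-d/p\ge\frac14$, so (b) follows from (a).

In case (c), the equation $D_t\zeta=\na B-\sum_k\zeta_k\na V_k$ and Gronwall's inequality bound $\|\zeta\|_{L^\infty}$. Hence $M<\infty$ for some $\e>0$. The first bound of Proposition \ref{prop:vel} does not use $M'$, and it gives $\|U\|_{C^{1/2}}\les1$. By interpolation $\|U\|_{C^{3/4}}^2\les1+\|\na U\|_{L^\infty}$. Thus $M'<\infty$, and Theorem \ref{thm:main} applies. \qed

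\end{document}
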